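\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thm-no-num}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bfk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Mat}{{\rm M}}
\newcommand{\tp}{{\sf T}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
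\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Centers of generic algebras with involution]{The centers of generic algebras with involution of degree $8m$ are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the center of the generic algebra of degree $n$ with symplectic or orthogonal involution is purely transcendental whenever $n$ is even and not divisible by $16$, over any field of characteristic different from two. In degree $8m$ with $m$ odd only retract rationality was known, by a theorem of Saltman and Tignol. The proof rests on a cubic hypersurface in a representation of $\PGSp_8$ whose generic twisted form has a rational double point. As an application, we show that the universal moduli space of rank two bundles with canonical determinant on complex plane curves of degree $d\geq4$ is stably rational whenever $8$ does not divide $d$.
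\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Rationality problems for generic algebras}
Let $G$ be a linear algebraic group over a field $\bfk$ and let $V$ be a generically free representation. Noether's problem asks whether the field $\bfk(V)^G$ is rational, or at least stably rational; see \cite{CTS} for a survey. The best known connected example is the action of $\PGL_n$ on pairs of matrices by conjugation. Its field of invariants is the center of the generic division algebra of degree $n$. This field is rational for $n\leq4$ \cite{For3,For4}, and over $\CC$ it is stably rational when $n$ divides $420$ \cite{BLB,Kat,Sch}.

The same question arises for algebras with an involution of the first kind, which are the algebras of exponent at most two. Assume that ${\rm char}(\bfk)\neq2$ and set
\[
Z_n^-=\bfk(\Mat_n\oplus\Mat_n)^{\PGSp_n},\qquad Z_n^+=\bfk(\Mat_n\oplus\Mat_n)^{\PGO_n},
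\]
where $n$ is even in the first case. These are the centers of the generic algebras with symplectic and orthogonal involution \cite{Pro,BS}. Earlier results depend on the power of two dividing $n$. With $m$ odd, they are as follows.
\begin{itemize}
\item For $n=m$ and $n=2m$ the fields are rational, by Berele--Saltman \cite{BS} and Saltman \cite{Sal}; see also Beneish \cite{Ben}.
\item For $n=4m$ Saltman \cite{Sal} proved that they are stably rational.
\item For $n=8m$ Saltman and Tignol \cite{ST} proved the weaker statement that they are retract rational.
\end{itemize}
Degree eight is the first in which an algebra with involution of $2$-power degree need not be a tensor product of quaternion algebras \cite{ART}. As far as we know, stable rationality was not known for any $n$ divisible by $8$. We settle the case $n=8m$, and we obtain rationality for $n=4m$ as well.

\begin{thm-no-num}
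Let $\bfk$ be a field of characteristic different from $2$, and let $n$ be an even positive integer that is not divisible by $16$.
\begin{itemize}
\item The fields $Z_n^-$ and $Z_n^+$ are purely transcendental over $\bfk$.
\item If $G$ is one of $\PGSp_n$, $\PGO_n$, $\GL_n/\mu_2$, $\SL_n/\mu_2$, then $\bfk(V)^G$ is stably rational for every generically free representation $V$ of $G$.
\end{itemize}
\end{thm-no-num}

We do not decide the problem when $16$ divides $n$.

The group $\GL_{2d}/\mu_2$ also governs the ways of writing a plane curve of degree $d$ as a Pfaffian. This gives a geometric consequence.

\begin{thm-no-num}
Let $d\geq4$ be an integer that is not divisible by $8$. The moduli space of pairs $(C,E)$, where $C\subset\PP^2_{\CC}$ is a smooth curve of degree $d$ and $E$ is a stable bundle of rank two on $C$ with canonical determinant, is stably rational.
\end{thm-no-num}

The new cases are those with $d\equiv4\pmod 8$. For $d=4$ the space is birational to the family of Coble quartics \cite{NR} over the space of plane quartics.

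\subsection*{A cubic hypersurface and its twisted forms}
Let $A$ be an algebra of degree eight with a symplectic involution. A symmetric element of $A$ satisfies a quartic equation
\[
x^4-c_1x^3+c_2x^2-c_3x+c_4=0.
\]
The equations $c_1=c_3=0$ define a cubic hypersurface in a vector space of dimension $27$. Rowen \cite{Row} used points of such a cubic to produce quadratic subfields of division algebras of degree eight and exponent two.

We use the birational geometry of the whole cubic. A quadratic subfield gives a rational double point, so the cubic is a rational variety. On the other hand, a general point $x$ of the cubic determines the quadratic subalgebra generated by $x^2$, and the fibers of this map are open in linear spaces. Together, these two facts let us replace $\PGSp_8$ by the stabilizer of a quadratic subalgebra. Two open orbits and the isomorphism $\SL_4/\mu_2\simeq\SO_6$ then reduce the problem to the invariants of three vectors in a plane. We keep count of the variables added along the way and find the following.

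\begin{thm-no-num}
The field $\bfk(\Mat_8)^{\PGSp_8}$ becomes rational after adjoining $28$ independent variables.
\end{thm-no-num}

The second matrix in the definition of $Z_8^-$ supplies $64$ variables, so $Z_8^-$ is rational.

\subsection*{Notation}
The base field $\bfk$ has characteristic different from $2$. Varieties are geometrically integral and quasi-projective. Algebraic groups are linear and smooth, and may be disconnected. We write $\PGSp_n=\Sp_n/\mu_2$, and $\PGO_n$ is the full group of automorphisms of $\Mat_n$ commuting with the transposition $g\mapsto g^{\tp}$.

For a field $F$ we denote by $F^{(r)}$ a purely transcendental extension of $F$ in $r$ variables. An extension $F/\bfk$ is \emph{rational} if $F\simeq\bfk^{(r)}$ for some $r$, and \emph{stably rational} if some $F^{(r)}$ is rational. All isomorphisms of fields are over $\bfk$.

\section{Preliminaries}
This section collects standard facts on fields of invariants (Section~\ref{sub:inv}), Severi--Brauer varieties (Section~\ref{sub:SB}) and symplectic involutions (Section~\ref{sub:symp}).

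\subsection{Fields of invariants}\label{sub:inv}
An action of $G$ on a variety $X$ is \emph{generically free} if a dense open subset of $X$ is a $G$-torsor over a variety. The generic fiber of this torsor is a $G$-torsor $T$ over $F=\bfk(X)^G$. For a $G$-variety $Y$ we write ${}^TY=(T\times Y)/G$ for its twisted form over $F$. We use the following facts, for which we refer to \cite[Section 3]{CTS}, \cite{DR} and \cite[Part 1, Section 5]{GMS}.

\begin{enumerate}
\item[(A)] \emph{Twisting.} If $X$ is generically free, then $\bfk(X\times Y)^G=F({}^TY)$.
\item[(B)] \emph{The no-name lemma.} If $X$ is generically free and $V$ is a representation, then $\bfk(X\times V)^G\simeq F^{(\dim V)}$. Hence the fields of invariants of any two generically free representations are stably isomorphic.
\item[(C)] \emph{Slices.} Let $H\subset G$ be a smooth subgroup. Suppose that a dense open subset of $Y$ maps equivariantly to $G/H$, and that the fiber over the base point is a variety $S$. Then this open subset is $G\times^HS$, so
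\[
\bfk(X\times Y)^G=\bfk(X\times S)^H
\]
for every $G$-variety $X$. Moreover $X\times Y$ is generically free for $G$ if and only if $X\times S$ is generically free for $H$. When $Y$ has a dense orbit $G/H$, this applies with $S$ a point.
\item[(D)] \emph{Versality.} If $X$ is a generically free representation, then every $G$-torsor over an infinite extension $F'/\bfk$ is a fiber of $X\dashrightarrow X/G$ at an $F'$-point. The point can be taken in any given dense open subset.
\end{enumerate}

We also need an elementary consequence of Witt's extension theorem. Let $Q$ be a nondegenerate quadratic space of dimension $r$, and let $\varepsilon$ be the Gram determinant of a fixed basis.

\begin{enumerate}
\item[(E)] \emph{Gram matrices.} Over the nondegenerate symmetric matrices, the Gram matrix makes $Q^r$ an ${\rm O}(Q)$-torsor and $Q^{r-1}$ an $\SO(Q)$-torsor. The Gram matrix $\Gamma$ and the determinant $\delta$ make the variety of bases of $Q$ an $\SO(Q)$-torsor over $\{\det\Gamma=\varepsilon\delta^2\neq0\}$.
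\end{enumerate}

\subsection{Severi--Brauer varieties}\label{sub:SB}
Let $A$ be a central simple algebra of degree $n$ over a field $F$. Twisting the Grassmannian ${\rm Gr}(e,n)$ by the $\PGL_n$-torsor of $A$ gives the variety ${\rm SB}_e(A)$ of right ideals of reduced dimension $e$ \cite[Section 1.C]{KMRT}.

\begin{lm}\label{lm:SB}
\leavevmode
\begin{enumerate}
\item If the index of $A$ divides $e$, then ${\rm SB}_e(A)$ is rational over $F$.
\item If $Y$ and $Y'$ are Severi--Brauer varieties with the same Brauer class and $r=\dim Y'-\dim Y\geq0$, then $F(Y')\simeq F(Y)^{(r)}$.
\end{enumerate}
\end{lm}
\begin{proof}
In (1) we can write $A=I\oplus I'$ as a sum of right ideals, with $I$ of reduced dimension $e$. The complements of $I'$ form an open subset of ${\rm SB}_e(A)$ isomorphic to the affine space $\Hom_A(I,I')$.

In (2), let $Y_0$ be the Severi--Brauer variety of the division algebra in the given class. Linear projection makes an open subset of each of $Y$ and $Y'$ a vector bundle over $Y_0$. Thus both function fields are purely transcendental over $F(Y_0)$.
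\end{proof}

\subsection{Symplectic involutions}\label{sub:symp}
Let $n$ be even and fix an invertible skew-symmetric matrix $\omega\in\Mat_n$. Then
\[
\Sp_n=\{g\mid g\omega g^{\tp}=\omega\}.
\]
The map $v\mapsto v\omega^{-1}$ identifies the action $v\mapsto gvg^{\tp}$ of $\PGSp_n$ on $\Mat_n$ with the action by conjugation. It sends the symmetric matrices to the Lie algebra $\mathfrak{sp}_n$, and the skew-symmetric matrices to the space $J(n)$ of self-adjoint operators.

For $x=a\omega^{-1}\in J(n)$ put
\[
p_x(t)=\frac{{\rm Pf}(t\omega-a)}{{\rm Pf}(\omega)}=t^{n/2}-c_1(x)t^{n/2-1}+c_2(x)t^{n/2-2}-\cdots.
\]
The $c_i$ are invariant forms of degree $i$. The characteristic polynomial of $x$ is $p_x^2$, and $p_x(x)=0$ \cite[Section 2.A]{KMRT}. We write $J_0(n)$ for the kernel of $c_1$.

A $\PGSp_n$-torsor over a field $F$ corresponds to a central simple algebra $A$ of degree $n$ with a symplectic involution $\sigma$. The twisted form of $J(n)$ is the space $\Sym(A,\sigma)$ of symmetric elements. The forms $c_i$ descend to it, and $2c_1$ is the reduced trace.

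\begin{lm}\label{lm:free}
For $n\geq4$ the action of $\PGSp_n$ on $\Mat_n$ is generically free.
\end{lm}
\begin{proof}
We have $\Mat_n=\mathfrak{sp}_n\oplus J(n)$. The stabilizer of an element of $\mathfrak{sp}_n$ with distinct eigenvalues is a maximal torus. Its nonzero weights on $J(n)$ are the short roots $\pm e_i\pm e_j$, $i\neq j$. These generate the root lattice, which is the character group of the torus. So the stabilizer of a general point of $\Mat_n$ is the trivial group scheme.
\end{proof}

\section{Reduction to quadratic subalgebras}
The goal of this section is Proposition~\ref{prop:reduction}, which replaces $\PGSp_8$ by the stabilizer of a quadratic subalgebra. We describe the split cubic in Section~\ref{sub:cubic} and its generic twisted form in Section~\ref{sub:twisted}.

Here and in the next section $G=\PGSp_8$. We write matrices in blocks of size four and take $\omega=\diag(\omega_0,\omega_0)$. Set
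\[
j_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
H=\bigl((\Sp_4\times\Sp_4)\rtimes\langle s\rangle\bigr)/\mu_2.
\]
The group $H$ is the stabilizer of the line $[j_0]\in\PP(J_0(8))$. This holds scheme-theoretically, because $gj_0g^{-1}=cj_0$ forces $c^2=1$.

\subsection{The split cubic}\label{sub:cubic}
There is an $H$-stable decomposition
\[
J_0(8)=\bfk j_0\oplus P\oplus P',\qquad P=\{\diag(x_1,x_2)\mid x_1,x_2\in J_0(4)\},
\]
where $P'$ consists of the elements whose diagonal blocks vanish. The dimension of $P$ is $10$. For $x\in J_0(4)$ we have $p_x(t)=t^2-q(x)$, where $q$ is a nondegenerate quadratic form.

Define the affine cubic hypersurface
\[
X=\{x\in J_0(8)\mid c_3(x)=0\}.
\]
It has dimension $26$.

\begin{lm}\label{lm:cubic}
\leavevmode
\begin{enumerate}
\item The scheme $X$ is geometrically integral.
\item Let $j\in J_0(8)$ be defined over an algebraically closed field, and assume that $j^2$ is a nonzero scalar. Then $j$ is conjugate under $G$ to a multiple of $j_0$. Moreover the polynomial $c_3(y+\alpha j)$, in the variables $y\in J_0(8)$ and $\alpha$, has degree exactly one in $\alpha$.
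\end{enumerate}
\end{lm}
\begin{proof}
We may work over an algebraically closed field.

(1) The group $G$ is connected and has no nontrivial characters, so every irreducible factor of $c_3|_{J_0(8)}$ is invariant. Decompose the symplectic space into four orthogonal planes. Restrict $c_3$ to the operators acting on these planes by scalars $\lambda_1,\dots,\lambda_4$ with sum zero. The result is
\[
-(\lambda_1+\lambda_2)(\lambda_1+\lambda_3)(\lambda_2+\lambda_3).
\]
An irreducible factor of $c_3$ restricts to a nonconstant factor of this product that is symmetric in $\lambda_1,\lambda_2,\lambda_3$. It therefore has degree three.

(2) Rescale so that $j^2=1$. The two eigenspaces of $j$ are orthogonal and nondegenerate, of dimensions $2r$ and $8-2r$ with $0\leq r\leq4$. Since $c_1(j)=2r-4$ vanishes and the characteristic is not $2$, we get $r=2$. So we may assume $j=j_0$.

Let $\alpha$ be the coordinate along $j_0$ in the decomposition above. Conjugation by $j_0\in\Sp_8$ is the identity on $\bfk j_0\oplus P$ and is $-1$ on $P'$. Hence every monomial of $c_3$ has degree zero or two in the coordinates of $P'$. The monomials of the second kind have degree at most one in $\alpha$. To compute the others, take $x=\alpha j_0+\diag(x_1,x_2)$. Then
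\[
p_x(t)=\bigl((t-\alpha)^2-q(x_1)\bigr)\bigl((t+\alpha)^2-q(x_2)\bigr),
\]
which gives $c_3(x)=2\alpha\,(q(x_1)-q(x_2))$.
\end{proof}

For $x\in X$ put $j(x)=2x^2+c_2(x)$. We have $x^4+c_2x^2+c_4=0$ and $c_1(x^2)=-2c_2(x)$. It follows that
\begin{equation}\label{eq:j}
j(x)\in J_0(8),\qquad j(x)^2=c_2(x)^2-4c_4(x).
\end{equation}

\begin{lm}\label{lm:bundle}
Let $X^\circ\subset X$ be the open subset where $c_2^2\neq4c_4$, and let $P^\circ\subset P$ be the open subset where $q(x_1)\neq q(x_2)$. Then $X^\circ\simeq G\times^HP^\circ$.
\end{lm}
\begin{proof}
By \eqref{eq:j} and Lemma~\ref{lm:cubic}, the rule $x\mapsto[j(x)]$ defines an equivariant morphism $X^\circ\to G/H$. Let $S$ be the fiber over $[j_0]$, so that $X^\circ=G\times^HS$. Since $X^\circ$ is geometrically reduced and $H$ is smooth, $S$ is geometrically reduced. It is enough to find its geometric points.

If $x=\diag(x_1,x_2)$ lies in $P^\circ$, then $p_x$ is even and $j(x)=(q(x_1)-q(x_2))j_0$. So $x\in S$.

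Conversely, a point $x\in S$ commutes with $j_0$. Thus $x=\diag(x_1,x_2)$, where $x_1^2$ and $x_2^2$ are distinct scalars $r_1$ and $r_2$. The roots of $p_{x_i}$ are exactly the roots of $p_x=p_{x_1}p_{x_2}$ whose square is $r_i$. As $p_x$ is even, these roots, counted with multiplicity, are stable under change of sign. Hence $c_1(x_i)=0$ and $x\in P^\circ$.
\end{proof}

\subsection{The twisted cubic}\label{sub:twisted}
The next lemma is the first step of Rowen's theorem \cite{Row} on algebras of degree eight. A version for a prescribed involution is in \cite{BGT}. We include the argument, which is essentially Rowen's.

\begin{lm}\label{lm:Rowen}
Let $A$ be a central division algebra of degree eight over an infinite field $F$ of characteristic different from $2$, with a symplectic involution $\sigma$. There is an element $j\in\Sym(A,\sigma)$ with $c_1(j)=0$ and $j^2\in F^*$.
\end{lm}
\begin{proof}
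Choose $y\in\Sym(A,\sigma)$ with $p_y$ separable. Then $L=F[y]$ is a separable field extension of degree four, made of symmetric elements. The bilinear form $\frac12\Trd(uv)$ on $\Sym(A,\sigma)$ restricts to the trace form of $L$, so
\[
\Sym(A,\sigma)=L\oplus L^\perp.
\]
Pick a nonzero $z\in L^\perp$, and let $\lambda$ be the component of $z^{-1}$ in $L$.

There are an extension $F'/F$ of degree at most two and an invertible $\ell\in L\otimes F'$ such that $\Tr(\lambda\ell^2)=0$. If $\lambda=0$ we take $\ell=1$. Otherwise this equation defines a smooth quadric surface, which has a point over some $F'$ of degree at most two. Its $F'$-points are then dense, and the noninvertible elements lie geometrically on four planes.

The element $x=\ell^{-1}z\ell^{-1}$ of $A\otimes F'$ is symmetric and invertible. We have
\[
\Trd(x)=\Trd(\ell^{-2}z)=0,\qquad \Trd(x^{-1})=\Trd(\ell^2z^{-1})=2\Tr(\lambda\ell^2)=0.
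\]
Therefore $c_1(x)=0$ and $c_3(x)=c_4(x)c_1(x^{-1})=0$.

A projective cubic hypersurface with a point over a quadratic extension has a rational point, on the line joining that point to its conjugate. So there is a nonzero $x\in\Sym(A,\sigma)$ with $c_1(x)=c_3(x)=0$. If $j(x)\neq0$ we take $j=j(x)$ and use \eqref{eq:j}. If $j(x)=0$ then $x^2\in F$, and we take $j=x$. In both cases $j^2\neq0$, because $A$ is a division algebra.
\end{proof}

\begin{prop}\label{prop:reduction}
There is an isomorphism
\[
\bigl(\bfk(\Mat_8)^G\bigr)^{(26)}\simeq\bigl(\bfk(\Mat_8)^H\bigr)^{(10)}.
\]
\end{prop}
\begin{proof}
We compute $\bfk(\Mat_8\times X)^G$ in two ways. By Lemma~\ref{lm:bundle} and (C) it equals $\bfk(\Mat_8\oplus P)^H$. By Lemma~\ref{lm:free} and (B) this is the right-hand side.

Now put $F=\bfk(\Mat_8)^G$. Let $T$ be the generic torsor over $F$ and let $(A,\sigma)$ be the corresponding algebra with involution. We claim that $A$ is a division algebra. Otherwise it contains an idempotent different from $0$ and $1$, which spreads out over a dense open subset of $\Mat_8/G$. By (D), no algebra of degree eight with symplectic involution over an infinite extension of $\bfk$ would then be a division algebra. This fails for the tensor product of three generic quaternion algebras, and the claim follows.

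By (A) we have $\bfk(\Mat_8\times X)^G=F({}^TX)$. Here ${}^TX$ is the cubic $c_3=0$ in the kernel of $c_1$ on $\Sym(A,\sigma)$. Extend the element $j$ of Lemma~\ref{lm:Rowen} to a basis of this kernel, with coordinates $\alpha,y_1,\dots,y_{26}$. By Lemma~\ref{lm:cubic} the equation of ${}^TX$ is irreducible and has the form
\[
\alpha f(y_1,\dots,y_{26})+g(y_1,\dots,y_{26})=0,\qquad f\neq0.
\]
Solving for $\alpha$ gives $F({}^TX)=F(y_1,\dots,y_{26})$.
\end{proof}

\section{The center in degree eight}
We now compute the invariants of $H$. In Section~\ref{sub:orbits} we pass to a group whose identity component is $\GL_4/\mu_2$. In Section~\ref{sub:explicit} we write down free generators for one of its fields of invariants, and we deduce that $Z_8^-$ is rational (Theorem~\ref{thm:eight}).

\subsection{Two open orbits}\label{sub:orbits}
Let the group
\[
\widetilde H=\bigl((\GL_4\times\GL_4)\rtimes\langle s\rangle\bigr)/\mu_2
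\]
act on $\Mat_8$ by $v\mapsto gvg^{\tp}$. By Section~\ref{sub:symp}, this extends the action of $H$ considered so far. There is a decomposition into subrepresentations
\[
\Mat_8=\Omega\oplus B\oplus R.
\]
Here $\Omega$ consists of the skew-symmetric block diagonal matrices, and $B$ of the symmetric matrices with zero diagonal blocks. The space $R$ is spanned by the symmetric block diagonal matrices and the skew-symmetric matrices with zero diagonal blocks. The dimensions are $12$, $16$ and $36$.

The orbit of $\omega$ is open in $\Omega$, and its stabilizer is $H$. If we identify an element of $B$ with its upper right block $b$, the action on $B$ is
\[
(g_1,g_2)\cdot b=g_1bg_2^{\tp},\qquad s\cdot b=b^{\tp}.
\]
So the orbit of $b=1$ is open in $B$. Its stabilizer is
\[
U=\bigl(\GL_4\rtimes\langle s\rangle\bigr)/\mu_2,
\]
where $\GL_4$ is embedded by $g\mapsto(g,g^{-\tp})$ and $g^{-\tp}=(g^{\tp})^{-1}$.

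\begin{lm}\label{lm:orbits}
The representation $R\oplus\Omega^2$ of $U$ is generically free, and
\[
\bfk(\Mat_8)^H\simeq\bfk(R\oplus\Omega^2)^U.
\]
\end{lm}
\begin{proof}
Apply (C) to the two open orbits in turn:
\[
\bfk(\Mat_8)^H=\bfk(\Mat_8\oplus\Omega)^{\widetilde H}=\bfk(B\oplus R\oplus\Omega^2)^{\widetilde H}=\bfk(R\oplus\Omega^2)^U.
\]
Generic freeness follows from (C) and Lemma~\ref{lm:free}.
\end{proof}

\subsection{Explicit generators}\label{sub:explicit}
Let $Q$ be the six-dimensional space of skew-symmetric $4\times4$ matrices. Give it the symmetric bilinear form with
\[
\langle a,a\rangle={\rm Pf}(a)=a_{12}a_{34}-a_{13}a_{24}+a_{14}a_{23}.
\]
For $g\in\GL_4$ put $\rho(g)a=gag^{\tp}$. Then $\rho(g)$ multiplies the form by $\det g$ and has determinant $(\det g)^3$. The map $\rho$ induces the usual isomorphism $\SL_4/\mu_2\simeq\SO(Q)$.

Define $*\colon Q\to Q$ by
\[
2\langle a,*b\rangle=\sum_{i<j}a_{ij}b_{ij}.
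\]
It exchanges $b_{12}$ with $b_{34}$, $b_{13}$ with $-b_{24}$, and $b_{14}$ with $b_{23}$. So it is an isometry of order two and determinant $-1$.

We identify $\Omega$ with $Q\oplus Q$ by sending $\diag(a,b)$ to $(a,a')=(a,*b)$. The sum $\sum a_{ij}b_{ij}$ is invariant under $(a,b)\mapsto(\rho(g)a,\rho(g^{-\tp})b)$. Therefore the action of $U$ becomes
\begin{equation}\label{eq:action}
g\cdot(a,a')=\bigl(\rho(g)a,\ (\det g)^{-1}\rho(g)a'\bigr),\qquad s\cdot(a,a')=(*a',*a).
\end{equation}

\begin{prop}\label{prop:U}
The representation $\Omega^3$ of $U$ is generically free, and $\bfk(\Omega^3)^U$ is rational.
\end{prop}
\begin{proof}
The subgroup $\SL_4/\mu_2=\SO(Q)$ is normal in $U$. The quotient is $N=\Gm\rtimes\ZZ/2\ZZ$, where $g$ maps to $t=\det g$ and $s$ inverts $t$. We take invariants in stages.

\emph{The quotient by $\SO(Q)$.} A point of $\Omega^3$ is a list $(a_1,a_1',a_2,a_2',a_3,a_3')$ of six vectors in $Q$. Let $\Gamma$ be its Gram matrix and $\delta$ its determinant. By (E), the group $\SO(Q)$ acts generically freely, with field of invariants
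\[
\bfk(\Gamma,\delta),\qquad \det\Gamma=\varepsilon\delta^2,
\]
for a constant $\varepsilon\in\bfk^*$.

Write $\Gamma=(\Gamma_{ij})_{1\leq i,j\leq3}$ in blocks of size two. By \eqref{eq:action}, the group $N$ acts by $\Gamma_{ij}\mapsto h\Gamma_{ij}h^{\tp}$. For $t\in\Gm$ we have $h=\diag(\tau,\tau^{-1})$ with $\tau^2=t$, and the result does not depend on the choice of $\tau$. For $s$, the matrix $h$ exchanges the two coordinates.

The function $\delta$ is $N$-invariant. Indeed $g$ multiplies it by $t^3t^{-3}$. The element $s$ multiplies it by $\det(*)\cdot(-1)^3=1$, as it also exchanges three pairs of vectors.

\emph{Block diagonalization.} A general $\Gamma$ is uniquely of the form
\[
\Gamma=L\,\diag(\gamma_1,\gamma_2,\gamma_3)\,L^{\tp},
\]
where the $\gamma_i$ are symmetric $2\times2$ matrices and $L$ is block lower triangular with identity blocks on the diagonal. This is a birational change of coordinates. By uniqueness, $N$ acts by
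\[
\gamma_i\mapsto h\gamma_ih^{\tp},\qquad L_{ij}\mapsto hL_{ij}h^{-1}.
\]
Write
\[
\gamma_i=p_i\begin{pmatrix}z_i&1\\1&z_i'\end{pmatrix}.
\]
Each $p_i$ is invariant. The element $t$ sends $(z_i,z_i')$ to $(tz_i,t^{-1}z_i')$, and $s$ exchanges $z_i$ and $z_i'$. Thus $N$ acts on the three vectors $(z_i,z_i')$ as the orthogonal group of the form $zz'$. This action is generically free, and hence so is the action of $U$ on $\Omega^3$.

The action on the blocks of $L$ is linear, and the equation for $\delta$ does not involve them:
\begin{equation}\label{eq:delta}
\varepsilon\delta^2=-(p_1p_2p_3)^2\prod_{i=1}^3(1-z_iz_i').
\end{equation}
By (B) it remains to show that the field
\[
\bfk(p_i,z_i,z_i',\delta)^N=K(p_1,p_2,p_3,\delta),\qquad K=\bfk(z_i,z_i')^N,
\]
is rational. By (E), the field $K$ has transcendence degree five and is generated by the inner products $g_{ij}=\frac12(z_iz_j'+z_jz_i')$.

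\emph{The final change of variables.} Consider the ternary quadratic form $x^2-zz'$ and the four vectors
\[
v_0=(1,0,0),\qquad v_i=(1,z_i,z_i')\quad(i=1,2,3).
\]
Their inner products are $(v_0,v_i)=1$ and $(v_i,v_j)=1-g_{ij}$ for $i,j\geq1$. There is a unique relation
\[
v_0=\lambda_1v_1+\lambda_2v_2+\lambda_3v_3.
\]
The $\lambda_i$ are nonzero, and by uniqueness they lie in $K$. Put $b_{ij}=\lambda_i\lambda_j(1-g_{ij})$. Then
\[
\sum_jb_{ij}=\lambda_i\,(v_i,v_0)=\lambda_i,\qquad \sum_{i,j}b_{ij}=\sum_i\lambda_i=1.
\]
The first identity recovers the $\lambda_i$, and then the $g_{ij}$, from the $b_{ij}$. The second eliminates $b_{23}$. Therefore
\[
K=\bfk(b_{11},b_{22},b_{33},b_{12},b_{13}).
\]
With $\eta=\delta\lambda_1\lambda_2\lambda_3/(p_1p_2p_3)$, equation \eqref{eq:delta} reads
\[
\varepsilon\eta^2=-b_{11}b_{22}b_{33}.
\]
Solving for $b_{33}$, we obtain
\[
K(p_1,p_2,p_3,\delta)=\bfk(p_1,p_2,p_3,b_{11},b_{22},b_{12},b_{13},\eta).
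\]
This field has transcendence degree eight, so the eight generators are independent.
\end{proof}

\begin{thm}\label{thm:eight}
The field $\bigl(\bfk(\Mat_8)^{\PGSp_8}\bigr)^{(28)}$ is rational. In particular $Z_8^-$ is rational.
\end{thm}
\begin{proof}
Proposition~\ref{prop:reduction}, Lemma~\ref{lm:orbits} and two applications of (B) give
\[
\bigl(\bfk(\Mat_8)^G\bigr)^{(28)}\simeq\bigl(\bfk(\Mat_8)^H\bigr)^{(12)}\simeq\bfk(R\oplus\Omega^3)^U\simeq\bigl(\bfk(\Omega^3)^U\bigr)^{(36)}.
\]
The last field is rational by Proposition~\ref{prop:U}. Finally $Z_8^-\simeq(\bfk(\Mat_8)^G)^{(64)}$ by Lemma~\ref{lm:free} and (B).
\end{proof}

\section{The centers in other degrees}
It remains to remove odd factors from the degree (Section~\ref{sub:odd}) and to pass to orthogonal involutions (Section~\ref{sub:orth}). Reductions of this kind, up to stable isomorphism, are due to Katsylo and Schofield for $\PGL_n$ \cite{Kat,Sch}, and to Saltman for algebras with involution \cite{Sal}; see also \cite{Ben}. We give proofs because we need to control the number of variables.

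\subsection{Odd factors}\label{sub:odd}

\begin{prop}\label{prop:odd}
Let $n=em$, where $e\geq2$ is a power of two and $m$ is odd. Then $Z_n^-$ is isomorphic to a purely transcendental extension of $Z_e^-$.
\end{prop}
\begin{proof}
We may assume $m\geq3$. Put $F=\bfk(\Mat_n)^{\PGSp_n}$. By Lemma~\ref{lm:free} and (B) we have $Z_n^-\simeq F^{(n^2)}$.

Write the symplectic space as an orthogonal sum $W_1\oplus W_2$ with $\dim W_1=e$. The orbit of $W_1$ is open in ${\rm Gr}(e,n)$, with stabilizer
\[
G'=\bigl(\Sp(W_1)\times\Sp(W_2)\bigr)/\mu_2.
\]
The algebra $A$ of the generic torsor over $F$ has exponent at most two. Its index is therefore a power of two dividing $n$, and so it divides $e$. By (C), (A) and Lemma~\ref{lm:SB},
\[
\bfk(\Mat_n)^{G'}=F({\rm SB}_e(A))\simeq F^{(e(n-e))}.
\]

Next consider the representation
\[
V'=\Mat_e\oplus\Mat_e\oplus\Hom(W_1^{m-1},W_2)
\]
of $G'$, which acts on the first two summands through $\PGSp(W_1)$. The kernel of $G'\to\PGSp(W_1)$ is $\Sp(W_2)$. It acts freely on the isomorphisms $W_1^{m-1}\to W_2$. Pulling back the symplectic form identifies the quotient with the nondegenerate alternating forms on $W_1^{m-1}$, an open subset of a representation of $\PGSp(W_1)$. Hence $V'$ is generically free, and by (B) the field $\bfk(V')^{G'}$ is purely transcendental over $Z_e^-$.

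By (B) again, the field $F'=\bfk(\Mat_n\oplus V')^{G'}$ is purely transcendental over $Z_e^-$. It is also purely transcendental over $F$, of degree
\[
e(n-e)+2e^2+(n-e)^2=n^2-e(n-2e)\leq n^2.
\]
So $Z_n^-\simeq F^{(n^2)}$ is isomorphic to a purely transcendental extension of $F'$.
\end{proof}

\subsection{Orthogonal involutions}\label{sub:orth}

\begin{prop}\label{prop:orth}
For even $n$ we have $Z_n^+\simeq(Z_n^-)^{(n)}$.
\end{prop}
\begin{proof}
Let $W=\bfk^n$. The group $\PGL_n$ has open orbits in $\PP(\Sym^2W)$ and in $\PP(\Lambda^2W)$, with stabilizers $\PGO_n$ and $\PGSp_n$. By (C) and (A), the fields $Z_n^+$ and $Z_n^-$ are the function fields of the twisted forms of these projective spaces over $\bfk(\Mat_n\oplus\Mat_n)^{\PGL_n}$. Both are linear subvarieties of the twisted form of $\PP(W\otimes W)$, so they have the same Brauer class. Their dimensions differ by $n$, and Lemma~\ref{lm:SB} applies.
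\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\bfk$ be a field of characteristic different from $2$, and let $n$ be even and not divisible by $16$. Then $Z_n^-$ and $Z_n^+$ are rational over $\bfk$.
\end{thm}
\begin{proof}
By Propositions~\ref{prop:odd} and~\ref{prop:orth} it is enough to treat $Z_e^-$ for $e=2,4,8$. The case $e=8$ is Theorem~\ref{thm:eight}.

For $e=2$ we have $\PGSp_2=\SO(\mathfrak{sl}_2)$ and $\Mat_2=\bfk\oplus\mathfrak{sl}_2$, so the claim follows from (E).

For $e=4$ we have $\PGSp_4=\SO(J_0(4))$. The five-dimensional space $J_0(4)$ is a direct summand of $\Mat_4$, so $J_0(4)^4$ is a direct summand of $\Mat_4\oplus J_0(4)^3$. By (E) and (B), the invariants of the latter form a rational field. By Lemma~\ref{lm:free} this field is $(\bfk(\Mat_4)^{\PGSp_4})^{(15)}$, while $Z_4^-\simeq(\bfk(\Mat_4)^{\PGSp_4})^{(16)}$.
\end{proof}

By (B), the theorem also holds with any number $r\geq2$ of matrices in place of two.

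\begin{cor}\label{cor:groups}
Under the same assumptions, let $G$ be one of the groups $\PGSp_n$, $\PGO_n$, $\GL_n/\mu_2$, $\SL_n/\mu_2$. Then $\bfk(V)^G$ is stably rational for every generically free representation $V$.
\end{cor}
\begin{proof}
By (B) we only need one representation for each group. The first two groups are covered by Theorem~\ref{thm:main}.

Let $V=\Mat_n\oplus\Mat_n\oplus\Lambda^2\bfk^n$, with $\GL_n/\mu_2$ acting on the matrices by conjugation. There is an open orbit in the last summand, with stabilizer $\PGSp_n$. By (C), the representation $V$ is generically free and its field of invariants is $Z_n^-$.

Finally, the determinant representation of $\GL_n/\mu_2$ has an open orbit with stabilizer $\SL_n/\mu_2$. So (C) and (B) give $\bfk(V)^{\SL_n/\mu_2}\simeq(Z_n^-)^{(1)}$.
\end{proof}

Our argument leaves the following questions open.
\begin{enumerate}
\item Is $Z_{16}^-$ stably rational, or at least retract rational? We have no analogue of Lemma~\ref{lm:Rowen} in degree sixteen.
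\item Does Corollary~\ref{cor:groups} hold for the identity component of $\PGO_8$?
\item Does Theorem~\ref{thm:eight} have an analogue in characteristic two?
\end{enumerate}

\section{Rank two bundles on plane curves}
In this section $\bfk=\CC$ and $d\geq4$. Let $\Ncal_d$ be the moduli space of pairs $(C,E)$, where $C\subset\PP^2$ is a smooth curve of degree $d$ and $E$ is a stable bundle of rank two on $C$ with $\det E\simeq\omega_C$. It is an irreducible variety, fibered over the space of smooth plane curves. We identify its function field with a field of invariants of $\GL_{2d}/\mu_2$.

We use the following result of Beauville \cite[Proposition 5.1]{Bea}. Let $E$ be a bundle of rank two on a smooth plane curve $C$ of degree $d$, with $\det E\simeq\omega_C$ and ${\rm H}^0(C,E)=0$. Then there is a resolution
\[
0\longrightarrow\Ocal_{\PP^2}(-2)^{2d}\overset{M}{\longrightarrow}\Ocal_{\PP^2}(-1)^{2d}\longrightarrow E\longrightarrow0,
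\]
where $M$ is a skew-symmetric matrix of linear forms whose Pfaffian defines $C$. Conversely, if the Pfaffian of such a matrix defines a smooth curve, its cokernel is a bundle of this kind.

\begin{lm}\label{lm:pfaffian}
The representation $V=(\Lambda^2\CC^{2d})^3$ of $\GL_{2d}/\mu_2$ is generically free, and its field of invariants is $\CC(\Ncal_d)$.
\end{lm}
\begin{proof}
A general pair $(C,E)$ satisfies ${\rm H}^0(C,E)=0$. Indeed, let $g$ be the genus of $C$ and let $L$ be a general line bundle of degree $g-1$. The semistable bundle $L\oplus(\omega_C\otimes L^{-1})$ has no sections, and it deforms to stable bundles with the same determinant.

View $V$ as the space of skew-symmetric matrices of linear forms. By Beauville's result, taking cokernels defines a dominant invariant morphism from a dense open subset of $V$ to $\Ncal_d$.

Suppose that $M$ and $M'$ have the same stable cokernel $E$. An isomorphism of cokernels lifts uniquely to the resolutions, so $SM=M'S'$ for some $S,S'\in\GL_{2d}$. Transposing gives $(S')^{-\tp}M=M'S^{-\tp}$, which is a second isomorphism of resolutions. Since $E$ is simple, $(S')^{-\tp}=cS$ for a scalar $c$. Then $M'=cSMS^{\tp}$, so $M$ and $M'$ lie in the same orbit.

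If $SMS^{\tp}=M$, then $S$ induces an automorphism of $E$. Hence $S$ is a scalar, and $S=\pm1$. The general fibers of the morphism are thus free orbits, which proves the lemma in characteristic zero.
\end{proof}

\begin{thm}
If $d\geq4$ is not divisible by $8$, then $\Ncal_d$ is stably rational.
\end{thm}
\begin{proof}
Combine Lemma~\ref{lm:pfaffian} with Corollary~\ref{cor:groups} for $n=2d$.
\end{proof}

\begin{thebibliography}{KMRT98}

\bibitem[ART79]{ART} S.~A. Amitsur, L.~H. Rowen and J.-P. Tignol, \emph{Division algebras of degree $4$ and $8$ with involution}, Israel J. Math. \textbf{33} (1979), 133--148.

\bibitem[Bea00]{Bea} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48} (2000), 39--64.

\bibitem[BGT18]{BGT} K.~J. Becher, N. Grenier-Boley and J.-P. Tignol, \emph{Involutions and stable subalgebras}, J. Algebra \textbf{493} (2018), 381--409.

\bibitem[Ben05]{Ben} E. Beneish, \emph{Centers of generic algebras with involution}, J. Algebra \textbf{294} (2005), 41--50.

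\bibitem[BS88]{BS} A. Berele and D.~J. Saltman, \emph{The centers of generic division algebras with involution}, Israel J. Math. \textbf{63} (1988), 98--118.

\bibitem[BLB91]{BLB} C. Bessenrodt and L. Le Bruyn, \emph{Stable rationality of certain $\PGL_n$-quotients}, Invent. Math. \textbf{104} (1991), 179--199.

\bibitem[CTS07]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group)}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., Mumbai, 2007, 113--186.

\bibitem[DR15]{DR} A. Duncan and Z. Reichstein, \emph{Versality of algebraic group actions and rational points on twisted varieties}, J. Algebraic Geom. \textbf{24} (2015), 499--530.

\bibitem[For79]{For3} E. Formanek, \emph{The center of the ring of $3\times3$ generic matrices}, Linear and Multilinear Algebra \textbf{7} (1979), 203--212.

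\bibitem[For80]{For4} E. Formanek, \emph{The center of the ring of $4\times4$ generic matrices}, J. Algebra \textbf{62} (1980), 304--319.

\bibitem[GMS03]{GMS} S. Garibaldi, A. Merkurjev and J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series 28, Amer. Math. Soc., 2003.

\bibitem[Kat90]{Kat} P.~I. Katsylo, \emph{Stable rationality of fields of invariants of linear representations of the groups ${\rm PSL}_6$ and ${\rm PSL}_{12}$}, Math. Notes \textbf{48} (1990), 751--753.

\bibitem[KMRT98]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Colloquium Publications 44, Amer. Math. Soc., 1998.

\bibitem[NR87]{NR} M.~S. Narasimhan and S. Ramanan, \emph{$2\theta$-linear systems on abelian varieties}, in Vector bundles on algebraic varieties (Bombay, 1984), Oxford Univ. Press, 1987, 415--427.

\bibitem[Pro76]{Pro} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976), 306--381.

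\bibitem[Row78]{Row} L.~H. Rowen, \emph{Central simple algebras}, Israel J. Math. \textbf{29} (1978), 285--301.

\bibitem[Sal02]{Sal} D.~J. Saltman, \emph{Invariant fields of symplectic and orthogonal groups}, J. Algebra \textbf{258} (2002), 507--534.

\bibitem[ST02]{ST} D.~J. Saltman and J.-P. Tignol, \emph{Generic algebras with involution of degree $8m$}, J. Algebra \textbf{258} (2002), 535--542.

\bibitem[Sch92]{Sch} A. Schofield, \emph{Matrix invariants of composite size}, J. Algebra \textbf{147} (1992), 345--349.

\end{thebibliography}
\end{document}
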